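\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{Remark}{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Spectral Determinants and Eigenvalue Statistics\\ on Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We study the determinant $\det(\Delta-\lambda)$ on a compact translation surface as a function of the affine moduli. We show that its logarithm satisfies a wave equation whose right hand side is the trace of an operator of finite rank. The main result, derived from this equation, expresses the eigenvalue counting function $N(\Lambda)$ through the periodic cylinders of the surface, with an error $O(\Lambda^{1/6+\eps})$ in mean square over the affine orbit. It holds for every translation surface. It follows that the remainder in Weyl's law has exact order $\Lambda^{1/4}$ in mean square. It also follows that, for a random surface, the variance of the number of eigenvalues in $(\Lambda,\Lambda+W]$, where $\Lambda^{1/3+\eps}\le W=o(\Lambda^{1/2})$, is asymptotic to the mean of this number times a positive constant, namely twice a Siegel--Veech constant. This proves, in that range, the linear law predicted for pseudo-integrable systems.

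\section{Introduction}

A translation surface $X$ is obtained from finitely many Euclidean polygons by gluing pairs of sides by translations. It is flat away from finitely many conical points. Its geodesics keep their direction, and the closed ones fill cylinders. The group $GL_2^+(\R)$ acts on translation surfaces by deforming the polygons.

Kokotov and Korotkin \cite{KK} computed the determinant of the Laplacian on such surfaces, and Hillairet, Kalvin and Kokotov \cite{HKK} did the same for Mandelstam diagrams. Both works find differential equations for $\log\det\Delta$ in the moduli and then integrate them. The goal of this paper is to find an equation of this kind for $\log\det(\Delta-\lambda)$, which encodes the whole spectrum, and to use it to describe the fluctuations of the eigenvalues.

Translation surfaces are the basic examples of the pseudo-integrable systems of Richens and Berry \cite{RB}. Their spectra are expected to have intermediate statistics \cite{BGS1}. In particular, the variance of the number of eigenvalues in a window should be a positive multiple $\chi$ of its mean, whereas for random matrices it grows only logarithmically. Bogomolny, Giraud and Schmit \cite{BGS2} computed this {\it level compressibility} $\chi$ for certain rational triangles by summing over periodic cylinders.

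That computation is heuristic, because it discards diffraction at the conical points. A window of length $W$ at energy $\Lambda$ involves orbits of length $\Lambda^{1/2}/W$, and long orbits pass close to conical points many times. The rigorous trace formulas \cite{Hi1,FHH} describe the wave trace near a fixed time; see \cite{Hi2} for an application to clustering of eigenvalues. They do not cover times growing like a power of $\Lambda$. On flat tori this difficulty is absent, since Poisson summation is exact; there the mean square of the Weyl remainder goes back to \cite{Cr,Ke}, and the pair correlation of almost every torus was found in \cite{Sa}.

Our main result (Theorem~\ref{main}) is a trace formula for the unsmoothed counting function which includes all cylinders of length up to $\Lambda^{1/6}$. It holds for every $X$, in mean square over $gX$ with $g$ in a compact subset of $GL_2^+(\R)$, and its error is $O(\Lambda^{1/6+\eps})$. We deduce the asymptotics of the mean square of the Weyl remainder, which is of order $\Lambda^{1/2}$ (Theorem~\ref{weyl}). We also deduce the linear law for the number variance when $\Lambda^{1/3+\eps}\le W=o(\Lambda^{1/2})$, for every ergodic $SL_2(\R)$-invariant measure, with $\chi$ twice a Siegel--Veech constant (Theorem~\ref{comp}).

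The argument runs as follows. The Laplacian of $gX$ is an operator $H_Q$ on $X$ depending linearly on the matrix $Q=(g^Tg)^{-1}$. The positive matrices $Q$ form a light cone. We first show that the wave operator of this cone maps $\log\det(H_Q-\lambda)$ to the trace of an operator of bounded rank (Theorem~\ref{wave}). At $\lambda=0$ second variations of $\log\det\Delta$ along $SL_2(\R)$-orbits are central to the work of Eskin, Kontsevich and Zorich \cite{EKZ}, and our identity may be seen as a counterpart with a spectral parameter.

Next we split the spectral fluctuations according to their frequency in $Q$, using the plates familiar from the analysis of the wave equation \cite{Wo}. Frequencies away from the cone are controlled by Theorem~\ref{wave}. A plate near the cone is isolated by giving $Q$ an imaginary part of rank one. This damps all waves except those in a narrow sector, and for the damped operator diffraction can be estimated rather than computed.

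Two limitations should be stated. First, we do not reach windows shorter than $\Lambda^{1/3}$, and in particular not the scale of the mean level spacing. The threshold is natural for sums over cylinders: a cylinder of length $\ell$ has width $O(1/\ell)$, and this equals the Fresnel width $\ell^{1/2}\Lambda^{-1/4}$ when $\ell=\Lambda^{1/6}$. Second, the average over $g$ is essential to the method, so we obtain nothing about an individual rational billiard.

\section{Variational formula for the spectral determinant}

Let $X$ be a translation surface of genus at least two, with area $A$ and set of conical points $\Sigma$. For $\gamma\in\R^2\setminus\{0\}$ let $X_\gamma$ be the set of points lying on a closed geodesic, not necessarily primitive, which avoids $\Sigma$ and has holonomy $\gamma$. Put $X_0=X$ and
$$a(\gamma)=\Area(X_\gamma).$$
Sums over $\gamma$ run over the vectors with $a(\gamma)>0$.

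Every $X$ contains a cylinder \cite{Ma1}. The number of saddle connections $\sigma$ of length at most $R$ is $O(R^2)$ \cite{Ma2}, uniformly on compact subsets of a stratum \cite{EM}. A maximal cylinder has on its boundary a saddle connection not longer than its circumference, and a saddle connection bounds at most two cylinders. Therefore
\begin{equation}\label{masur}
\sum_{|\sigma|\le R}\frac1{|\sigma|}\lesssim R,\qquad \sum_{0<|\gamma|\le R}a(\gamma)\lesssim R^2,
\end{equation}
and there are $O(R^2)$ cylinders of circumference at most $R$. All estimates in this paper are uniform for $X$ in a compact subset of a stratum.

For a complex symmetric $2\times2$ matrix $Q$ with $\Re Q>0$, let $H_Q$ be the operator of the closed sectorial form $\int_XQ\nabla u\cdot\nabla\bar u$ on $H^1(X)$. Let $\mathcal P$ be the cone of real positive matrices. If $Q=(g^Tg)^{-1}\in\mathcal P$, then $H_Q$ is the Friedrichs Laplacian of $gX$. This surface has area $A/\sqrt{\det Q}$, and on it $\gamma$ has length $|\gamma|_Q=(Q^{-1}\gamma\cdot\gamma)^{1/2}$. We write $N(Q,\Lambda)$ for the number of its eigenvalues not exceeding $\Lambda$.

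The resolvent $G=(H_Q-\lambda)^{-1}$ is holomorphic near the convex set
$$\Omega=\{(Q,\lambda):\ \Re Q>0,\ \Im Q\ge0,\ \Im\lambda<0\}.$$
On $\Omega$ it satisfies $\|G\|\le|\Im\lambda|^{-1}$, has a symmetric kernel, and lies in every Schatten class $S_p$, $p>1$. Put
$$Z_m(Q,\lambda)=\Tr G^m,\qquad m\ge2 .$$
For real $Q$ this equals $-\partial_\lambda^m\log\det(H_Q-\lambda)/(m-1)!$. Let $\partial_1,\partial_2:H^1\to L^2$ be the flat derivatives and $\partial_a^*:L^2\to H^{-1}$ their adjoints. With $q=Q_{12}=Q_{21}$, set
$$\Box=\partial_{Q_{11}}\partial_{Q_{22}}-\tfrac14\partial_q^2,\qquad \mathcal R=\partial_1G\partial_2^*-\partial_2G\partial_1^* .$$

\begin{thm}\label{wave}
On $\Omega$ the rank of $\mathcal R$ is bounded by a constant depending only on the stratum, and
\begin{equation}\label{waveeq}
\Box Z_m=-\frac1{2(m-1)!}\,\partial_\lambda^m\Tr\mathcal R^2,\qquad m\ge2 .
\end{equation}
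\end{thm}

In other words, $\Box\log\det(H_Q-\lambda)=\frac12\Tr\mathcal R^2$ up to a linear function of $\lambda$.

\begin{proof}
Let $f\in C_0^\infty(X\setminus\Sigma)$. Then $\mathcal Rf=\partial_2G\partial_1f-\partial_1G\partial_2f$. On $X\setminus\Sigma$ the expression $H_Q-\lambda$ has constant coefficients, so it maps $\mathcal Rf$ to $\partial_2\partial_1f-\partial_1\partial_2f=0$. By density, the range of $\mathcal R$ consists of $L^2$ solutions of $(H_Q-\lambda)u=0$ on $X\setminus\Sigma$.

For real $Q$ these solutions form a space of dimension $n=\sum_p(2m_p+1)$, where $2\pi(m_p+1)$ are the conical angles; see \cite[Section 3]{HK}. The minors of order $n+1$ of $\mathcal R$ are holomorphic and vanish for real $Q$. Hence they vanish on $\Omega$.

We have $\int_Xdu\wedge d\bar v=0$ for $u,v\in H^1$. Thus $\partial_1^*\partial_2=\partial_2^*\partial_1=:M$ as maps $H^1\to H^{-1}$, and $H_Q=Q_{11}\partial_1^*\partial_1+Q_{22}\partial_2^*\partial_2+2qM$. If $H'$ and $H''$ are the derivatives of $H_Q$ in two directions, the corresponding second derivative of $Z_m$ is
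$$m\sum_{i+j=m}\Tr\bigl(G^{i+1}H'G^{j+1}H''\bigr)=\frac1{(m-1)!}\Tr\partial_\lambda^m(GH'GH'').$$
Put $P_{ab}=\partial_aG\partial_b^*$. These operators are bounded, their first $\lambda$-derivatives are Hilbert--Schmidt, and their higher $\lambda$-derivatives are of trace class. So factors may be permuted cyclically in all the terms below. The two expressions for $M$ give
$$\Tr\partial_\lambda^m(GMGM)=\Tr\partial_\lambda^m(P_{12}^2)=\Tr\partial_\lambda^m(P_{21}^2).$$
Consequently
$$(m-1)!\,\Box Z_m=\Tr\partial_\lambda^m\bigl(P_{12}P_{21}-\tfrac12P_{12}^2-\tfrac12P_{21}^2\bigr)=-\tfrac12\Tr\partial_\lambda^m(\mathcal R^2).$$
As $\mathcal R$ has bounded rank, it is holomorphic in trace norm, and (\ref{waveeq}) follows.
\end{proof}

We shall compare $Z_m$ with
$$Z_m^0=\sum_\gamma a(\gamma)\Phi_m(\gamma),\qquad \Phi_m(x)=\frac1{4\pi^2}\int_{\R^2}\frac{e^{ix\cdot\xi}\,d\xi}{(Q\xi\cdot\xi-\lambda)^m}.$$
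Since $\Box$ annihilates every function of $Q\xi\cdot\xi$, we have $\Box\Phi_m=0$ and $\Box Z^0_m=0$.

\section{The damped resolvent}

\subsection{Basic estimates}
From now on $\Lambda=k^2$ is large and $\rho=\log^2k$. A quantity is called {\it polynomial} if it is $O(k^C)$ for some $C$, and {\it negligible} if it is $O(k^{-C})$ for every $C$. Let $Q_0$ range over a compact subset of $\mathcal P$, let $e$ be a unit vector, and let $k^{-2}\le W\le\Lambda$, $|E|\le4\Lambda$, $1\le\kappa\le\infty$. In this section
\begin{equation}\label{par}
\begin{gathered}
\lambda=E-iW,\qquad Q=Q_0+i\kappa^{-1}e^\perp\otimes e^\perp,\\
T=\Lambda/W,\qquad \ell=k/W,\qquad d=(1+T/\kappa)^{-1/2}.
\end{gathered}
\end{equation}
Note that $1/2\le Td^2\le\kappa$. Informally, waves are absorbed within a distance $\ell$, and only those with momentum within an angle $d$ of $\pm e$ travel that far. Accordingly, we put $e'=Q_0e/|Q_0e|$ and introduce
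$$B=1+\frac{\partial_e^*\partial_e}{\Lambda}+\frac{\partial_{e^\perp}^*\partial_{e^\perp}}{\Lambda d^2},\qquad
|x|_*^2=\frac{(x\cdot e')^2}{\ell^2}+\frac{(x\cdot e'^\perp)^2}{\ell^2d^2}.$$
The norm $|\cdot|_*$ defines a flat metric on $X$. In this section and in the Appendix, distances, discs and neighborhoods refer to this metric. $\Area$ always means the original area, and $U^+$ is the $\rho$-neighborhood of $U$. The next lemma is an estimate of Combes--Thomas type \cite{CT}.

\begin{lem}\label{CT}
There is $c>0$ such that for every real $1$-Lipschitz function $\varphi$
$$\|B^{1/2}e^{c\varphi}Ge^{-c\varphi}B^{1/2}\|\lesssim W^{-1}.$$
This remains true if $Q$ and $\lambda$ are changed by complex amounts of size at most $c/T$ and $cW$. For $\kappa=\infty$ it holds for all $|\lambda|\le4\Lambda$ at distance at least $W$ from $[0,\infty)$.
\end{lem}
\begin{proof}
Since $\kappa^{-1}+T^{-1}=W/(\Lambda d^2)$, we have
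\begin{equation}\label{coer}
W\|B^{1/2}u\|^2\lesssim\Im\langle(H_Q-\lambda)u,u\rangle+\frac1{8T}\Re\langle(H_Q-\lambda)u,u\rangle .
\end{equation}
This gives the bound for $\varphi=0$. In the last case of the lemma, the bound for $\varphi=0$ follows from the spectral theorem.

Conjugation by $e^{c\varphi}$ adds to the form terms bounded by $c|Q\nabla\varphi\cdot\nabla u||u|$ and $c^2|\nabla\varphi|^2|u|^2$. Here $|Q\nabla\varphi\cdot e|=|\nabla\varphi\cdot Q_0e|\lesssim1/\ell$ and $|\nabla\varphi|\le1/(\ell d)$, while $\|\partial_eu\|\le k\|B^{1/2}u\|$ and $\|\partial_{e^\perp}u\|\le kd\|B^{1/2}u\|$. So the added terms contribute $O(c+c^2/(Td^2))\,W\|B^{1/2}u\|^2$. The changes of $Q$ and $\lambda$ contribute $O(c)W\|B^{1/2}u\|^2$. A Neumann series completes the proof.
\end{proof}

We record three consequences.

(a) The $S_p$ norms of $G$, $p>1$, are polynomial, because $B\ge1+H_I/\Lambda$. If $U$ and $V$ are at distance at least $\rho/10$, then $1_UG1_V$ has negligible norm, and so, by interpolation, negligible Hilbert--Schmidt norm.

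(b) The same argument for the symbol allows a shift of the contour in $\Phi_m$. It gives $|\Phi_m(x)|\le k^Ce^{-c|x|_*}$ for $m\ge2$. Hence $Z_m$ and $Z_m^0$ are polynomial in the complex neighborhood of Lemma~\ref{CT}. Moreover, $|Q\xi\cdot\xi-\lambda|\gtrsim|Q_0\xi\cdot\xi-E|+W+(\xi\cdot e^\perp)^2/\kappa$. Integrating in polar coordinates, we get
\begin{equation}\label{sup}
|\Phi_m(x)|\lesssim W^{1-m}d\qquad(m\ge2,\ \Lambda\le E\le2\Lambda).
\end{equation}

(c) The operator $\mathcal R$ does not change under a rotation of the frame, so $\|\mathcal R\|\lesssim k\cdot kd/W=Td$. Theorem~\ref{wave} and Cauchy's estimates in $\lambda$ give
\begin{equation}\label{source}
|\Box Z_m|\lesssim W^{-m}T^2d^2\le W^{-m}T\kappa .
\end{equation}

\subsection{Local density of states}
For $U\subset X$ put
$$\mu(U)=W^2\|G1_U\|_{\HS}^2 .$$
This is a measure on $X$, and $|\Tr 1_UG^m|\le W^{-m}\mu(U)$. For fixed $Q$ and $E$ it increases with $W$, because the resolvent identity gives $W\|G(E-iW)f\|\le W'\|G(E-iW')f\|$ for $W'\ge W$.

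\begin{lem}\label{mean}
If $d\ge1/k$, then $\Lambda^{-1}\int_\Lambda^{4\Lambda}\mu(U)\,dE\lesssim\rho\,Wd\Area(U^+)$, up to a negligible term.
\end{lem}
\begin{proof} See Appendix. \end{proof}

\begin{lem}\label{reg}
Suppose that $d\ge1/k$ and that no saddle connection has $|\sigma|_*\le100\rho$. Then $\mu(U)\lesssim\rho^3Wd\Area(U^+)$ for all $E\in[\Lambda,2\Lambda]$.
\end{lem}
\begin{proof} See Appendix. \end{proof}

These two lemmas yield a second moment bound when we sum over directions. We write $\mu_e$ to show the dependence on $e$.

\begin{prop}\label{second}
Let $d\ge1/k$ and let $\Theta$ be a $d$-separated set of directions. For $e\in\Theta$ let $U_e$ be a set independent of $E$ with $\Area(U_e^+)\le\alpha$, where $1/\alpha$ is polynomial. Then
$$\sum_{e\in\Theta}\frac1\Lambda\int_\Lambda^{2\Lambda}\mu_e(U_e)^2\,dE\lesssim\rho^C\alpha^2\,Wd\,(W+Td).$$
\end{prop}
\begin{proof}
Keep $Q$ fixed and replace $W$ by $W'=2^jW$, $j\ge0$. Denote the new parameters by $T',\ell',d'$. Then $d'\ge d$, $\ell'\le\ell$, $\ell'd'\le\ell d$ and $T'd'^2\le Td^2$. In particular, neighborhoods shrink.

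For each $e$ let $W'_e$ be the first $W'$ at which the hypothesis of Lemma~\ref{reg} holds. It satisfies $W'_e\le\max(W,C\rho k)$. By monotonicity and Lemma~\ref{reg},
$$\sup_E\mu_e(U_e)\lesssim\rho^3\alpha\,W_e'd_e' .$$
If $W_e'=W'>W$, the hypothesis fails at $W'/2$. Then some saddle connection $\sigma$ has $|\sigma|\lesssim\rho\ell'$ and makes an angle $O(\rho\ell'd'/|\sigma|)$ with the line of $e'$. The map $e\mapsto e'$ is uniformly bi-Lipschitz. So, by (\ref{masur}), the number of such $e\in\Theta$ is at most a constant times
$$\sum_{|\sigma|\lesssim\rho\ell'}\Bigl(1+\frac{\rho\ell'd'}{|\sigma|d}\Bigr)\lesssim\frac{\rho^2\ell'^2d'}{d}.$$
Their contribution to $\sum_eW'_ed'_e$ is $O(\rho^2T'd'^2/d)=O(\rho^2Td)$. The directions with $W_e'=W$ contribute $O(W)$. Hence $\sum_eW'_ed'_e\lesssim W+\rho^3Td$. It remains to bound one factor $\mu_e(U_e)$ by its supremum and the other by Lemma~\ref{mean}.
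\end{proof}

\subsection{Contribution of the cylinders}
Away from $\Sigma$ the kernel of $G^m$ is given by the method of images. This leads to the following comparison.

\begin{lem}\label{images}
Let $U$ be the $3\rho$-neighborhood of $\Sigma$. Then $\Area(U^+)\lesssim\rho^2\ell^2d$, and for $\Lambda\le E\le2\Lambda$
$$|Z_m-Z_m^0|\lesssim W^{-m}\bigl(\mu(U)+\rho^CTd^2\bigr).$$
If $\kappa=\infty$ and $W\ge k^{3/2}$, then $|Z_m-Z_m^0|\lesssim W^{-m}\rho^2T^2$ for all $|\lambda|\le4\Lambda$ at distance at least $W$ from $[0,\infty)$.
\end{lem}
\begin{proof} See Appendix. \end{proof}

\section{Trace formula for the counting function}

Let $J_1$ be the Bessel function. Put $j(E,r)=\sqrt E\,J_1(\sqrt E\,r)/(2\pi r)$ for $r>0$ and $j(E,0)=E/(4\pi)$. The term $\gamma=0$ in the next theorem is thus the Weyl term.

\begin{thm}\label{main}
For every translation surface $X$, every compact $\mathcal C\subset\mathcal P$ and every $\eps>0$,
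$$\int_{\mathcal C}\Bigl|N(Q,\Lambda)-\frac1{\sqrt{\det Q}}\sum_{|\gamma|\le\Lambda^{1/6}}a(\gamma)\,j(\Lambda,|\gamma|_Q)\Bigr|^2dQ\lesssim\Lambda^{1/3+\eps}.$$
\end{thm}

We first estimate $Z_m$ in mean square (Proposition~\ref{plates}), then treat the sums over cylinders (Lemma~\ref{orth}), and finally recover $N$ by a contour integral. Fix a small $\eps>0$ and an integer $m\ge10/\eps$. The constant $C$ in $k^{C\eps}$ is always absolute. For fixed $W$ we write
$$\|F\|^2=\frac1\Lambda\int_\Lambda^{2\Lambda}\!\!\int_{\mathcal C}|F(Q,E-iW)|^2\,dQ\,dE .$$

\subsection{Decomposition in frequency}

\begin{prop}\label{plates}
Let $k^{-2}\le W\le\Lambda k^{-2\eps}$. Put $F_m=Z_m-Z^0_m$ if $W\ge k^{2/3}$, and $F_m=Z_m-A\Phi_m(0)$ otherwise. Then $\|F_m\|\lesssim W^{-m}k^{1/3+C\eps}$.
\end{prop}
\begin{proof}
Set $\kappa=k^\eps\max(1,Tk^{-4/3})$. Then $k^\eps\le\kappa\le Tk^{-\eps}$ and $d\asymp(\kappa/T)^{1/2}\gtrsim k^{-2/3}$.

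1. {\it The damped estimate.} For every $d$-separated set $\Theta$, uniformly in $Q_0$,
\begin{equation}\label{damped}
\sum_{e\in\Theta}\frac1\Lambda\int_\Lambda^{2\Lambda}|F_m(Q_0+i\kappa^{-1}e^\perp\otimes e^\perp,E-iW)|^2dE\lesssim W^{-2m}k^{2/3+C\eps}.
\end{equation}
Indeed, let $W\ge k^{2/3}$, so that $Td^2\asymp k^\eps$ and $\ell\le k^{1/3}$. We apply Lemma~\ref{images} and Proposition~\ref{second} with $\alpha\asymp\rho^2\ell^2d$. Since $T=k\ell$, the left hand side is at most a constant times
$$W^{-2m}\rho^C\bigl(\ell^4d^3W(W+Td)+(Td^2)^2/d\bigr)\lesssim W^{-2m}\rho^C(Td^2)^2(d^{-1}+\ell^2).$$
Now let $W<k^{2/3}$, so that $d\asymp k^{\eps/2-2/3}$. By (\ref{sup}), $|F_m|\lesssim W^{-m}(\mu(X)+Wd)$. Proposition~\ref{second} with $\alpha=A$ gives the bound $W^{-2m}\rho^C(W^2d+\Lambda d^2)$. This proves (\ref{damped}) in both cases.

2. {\it A partition of unity.} Fix $E$ and a function $\zeta\in C_0^\infty(\mathcal P)$ equal to $1$ near $\mathcal C$. The variable dual to $Q$ is a real symmetric matrix $\omega$, with phase $\Tr(\omega Q)$. The symbol of $\Box$ is $-\det\omega$. Let $\omega_1,\omega_2$ be the eigenvalues of $\omega$, with $|\omega_1|\ge|\omega_2|$.

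Divide the frequency space into a low region $|\omega_1|<Tk^{-\eps}$, a high region $|\omega_1|>Tk^\eps$, and shells $h\le|\omega_1|<2h$ for $O(\log k)$ intermediate values of $h$. Divide each shell into a near part $|\omega_2|\le\kappa$ and far parts $\kappa'<|\omega_2|\le2\kappa'$, where $\kappa'=2^j\kappa$, $j\ge0$. For the near part put $\kappa'=\kappa$. Finally, cut each part into plates by confining the eigenvector of $\omega_2$ to arcs of length about $(\kappa'/h)^{1/2}$. To a plate whose arc has midpoint $e^\perp$ we assign the matrix $v=e^\perp\otimes e^\perp/\kappa'$.

Convolve the indicator functions of all these sets with a smooth probability density supported in a ball of radius $c\kappa$, with $c$ small. We obtain functions $p\ge0$ with $\sum p=1$ and $|\partial^\beta p|\lesssim\kappa^{-|\beta|}$. For a plate, $|\Tr(v\omega)|\lesssim1$ on the support of $p$. For a far plate, also $|\det\omega|\asymp h\kappa'$ there.

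3. {\it The high and low regions.} By Cauchy's estimates, $|\partial_Q^\beta F_m|\lesssim T^{|\beta|}k^{C'}$ with $C'$ independent of $\beta$. So the high region contributes a negligible amount to $\zeta F_m$.

Next, $F_n$ is homogeneous of degree $-n$ in $(Q,\lambda)$ and $\partial_\lambda F_n=nF_{n+1}$. Hence $F_{n+1}=-(\mathcal E+n)F_n/(n\lambda)$, where $\mathcal E$ is the Euler field in $Q$. Thus $\lambda^{m-2}\zeta F_m$ is obtained from $F_2$ by a fixed differential operator of order $m-2$. For real $Q$, Weyl's law, (\ref{masur}) and (\ref{sup}) give $W^2|F_2|\lesssim k^3$. The low region therefore contributes, in $L^2$, at most a constant times
$$\Lambda^{2-m}(Tk^{-\eps})^{m-2}W^{-2}k^3\le W^{-m}.$$

4. {\it The plates.} Put $f_s=\zeta F_m(\cdot+isv)$ for $0\le s\le1$. The Cauchy--Riemann equations give
$$\frac{d}{ds}\bigl(e^{s\Tr v\omega}\hat f_s\bigr)=-ie^{s\Tr v\omega}\bigl((\partial_v\zeta)F_m(\cdot+isv)\bigr)^{\wedge}.$$
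The multiplier $pe^{s\Tr v\omega}$ is smooth on the scale $\kappa\ge k^\eps$ and has support of polynomial size. So its kernel is negligible at any fixed positive distance from the origin. As $\partial_v\zeta$ vanishes near $\mathcal C$, we obtain on $\mathcal C$, up to a negligible term,
$$p(D)(\zeta F_m)=\bigl(pe^{\Tr v\omega}\bigr)(D)\bigl(\zeta F_m(\cdot+iv)\bigr).$$
For a far plate the multiplier $pe^{\Tr v\omega}/\det\omega$ is smooth on the same scale, and $[\Box,\zeta]$ vanishes near $\mathcal C$. So on $\mathcal C$, again up to a negligible term,
$$p(D)(\zeta F_m)=-\Bigl(\frac{pe^{\Tr v\omega}}{\det\omega}\Bigr)(D)\bigl(\zeta\,\Box F_m(\cdot+iv)\bigr).$$
We have $|\sum p\,y_p|^2\le\sum p|y_p|^2$ for any numbers $y_p$. By Plancherel's theorem, the squared $L^2(\mathcal C)$ norm of the sum over all plates is therefore at most a constant times
\begin{equation}\label{two}
\sum_{\rm near}\|\zeta F_m(\cdot+iv)\|_{L^2}^2+\sum_{\rm far}(h\kappa')^{-2}\|\zeta\,\Box F_m(\cdot+iv)\|_{L^2}^2,
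\end{equation}
up to a negligible term.

The directions of the near plates in one shell split into $O(k^\eps)$ sets which are $d$-separated. By (\ref{damped}), the average over $E$ of the first sum is $O(W^{-2m}k^{2/3+C\eps})$. In the second sum $\Box F_m=\Box Z_m$, so by (\ref{source}) each term is $O(W^{-2m}T^2/h^2)=O(W^{-2m}k^{2\eps})$. There are $O(k^\eps/d)$ far plates, and $1/d\lesssim k^{2/3}$. This proves the proposition.
\end{proof}

\subsection{Sums over cylinders}
Call two vectors $\gamma,\gamma'$ {\it close} if $\min_\pm|\gamma\pm\gamma'|\le k^{\eps-1}$.

\begin{lem}\label{orth}
Let $\psi\in C_0^\infty(\mathcal P)$, $\psi\ge0$, $\Lambda\le E\le2\Lambda$ and $R\le k^{1/3+\eps}$. Let $b_\gamma(Q)$, $0<|\gamma|\le R$, be smooth functions whose derivatives of each order are $O(\beta_\gamma)$, with $\beta_\gamma$ polynomial. In the expansion of
$$I=\int\Bigl|\sum_{0<|\gamma|\le R}a(\gamma)b_\gamma e^{\pm i\sqrt E|\gamma|_Q}\Bigr|^2\psi\,dQ$$
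the pairs which are not close contribute a negligible amount. For $0<|\gamma|\le R$,
\begin{equation}\label{mass}
\sum_{\gamma'\text{ close to }\gamma}a(\gamma')\lesssim1+R^3k^{\eps-1}.
\end{equation}
Consequently $I\lesssim(1+R^3k^{\eps-1})\sum a(\gamma)\beta_\gamma^2$, up to a negligible term.
\end{lem}
\begin{proof}
The gradient of $|\gamma|_Q$ with respect to $Q^{-1}$ is $\gamma\otimes\gamma/(2|\gamma|_Q)$, a bi-Lipschitz function of $\gamma\in\R^2/\pm$. Put $\delta=\min_\pm|\gamma\pm\gamma'|$. The phase $|\gamma|_Q-|\gamma'|_Q$ then has gradient of size $\asymp\delta$ and higher derivatives $O(\delta)$. Repeated integration by parts proves the first assertion.

Let $\eta=k^{\eps-1}$. Consider the cylinders carrying a closed geodesic with holonomy within $\eta$ of $\gamma$. Each of them carries only one such holonomy, and their directions differ by $O(\eta/|\gamma|)$. If two of them meet, they are not parallel, and a closed geodesic of each crosses the other from side to side. Both then have width $O(\eta)$ and area $O(\eta R)$. So those of area greater than $C\eta R$ are disjoint and have total area at most $A$. The others number $O(R^2)$. This proves (\ref{mass}), and Schur's test gives the last assertion.
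\end{proof}

\subsection{Proof of the trace formula}
\begin{proof}[Proof of Theorem~\ref{main}]
Put $L=k^{1/3-\eps}$ and $Z_m^\flat=\sum_{|\gamma|\le L}a(\gamma)\Phi_m(\gamma)$. For real $Q$, $r=|\gamma|_Q>0$ and $s=\sqrt{-\lambda}$,
$$\Phi_m(\gamma)=\frac{(r/2s)^{m-1}K_{m-1}(sr)}{2\pi(m-1)!\sqrt{\det Q}},$$
where $K_{m-1}$ is the Macdonald function. Let $\lambda=E-iW$ with $\Lambda\le E\le2\Lambda$ and $0<W\le\Lambda$. The standard asymptotics of $K_{m-1}$ show that $\Phi_m(\gamma)=e^{-i\sqrt Er}b_\gamma$, where
\begin{equation}\label{hankel}
|\partial_Q^\beta b_\gamma|\lesssim W^{-m}(r/\ell)^me^{-cr/\ell}\,k^{1/2}r^{-3/2}.
\end{equation}

We claim that
\begin{equation}\label{flat}
\|Z_m-Z^\flat_m\|\lesssim W^{-m}k^{1/3+C\eps}\qquad(k^{-2}\le W\le\Lambda).
\end{equation}
If $W<k^{2/3}$, then $r/\ell\lesssim k^{-\eps}$ for $|\gamma|\le L$. So the terms $\gamma\ne0$ of $Z_m^\flat$ sum to $O(W^{-m})$, and (\ref{flat}) follows from Proposition~\ref{plates}. If $W\ge k^{2/3}$, the terms of $Z^0_m$ with $|\gamma|>\rho k^{1/3}$ are negligible. Lemma~\ref{orth}, (\ref{hankel}) and (\ref{masur}) then give
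$$W^{2m}\|Z^0_m-Z_m^\flat\|^2\lesssim k^{C\eps}\sum_{|\gamma|>L}a(\gamma)\,k|\gamma|^{-3}+1\lesssim k^{2/3+C\eps}.$$
We combine this with Proposition~\ref{plates} if $W\le\Lambda k^{-2\eps}$, and with the last part of Lemma~\ref{images} otherwise. This proves (\ref{flat}).

For $W<k^{-2}$ and real $Q$ we use $|Z_m|\le W^{-m}\mu(X)$, where $\mu(X)=\sum_jW^2/|\lambda_j-\lambda|^2$ and $\lambda_j$ are the eigenvalues of $H_Q$. By Weyl's law, $\mu(X)\lesssim\Lambda$, and its average over $E$ is $O(W)$. Also $|Z_m^\flat|\lesssim L^2$. Hence
\begin{equation}\label{tiny}
\|Z_m-Z_m^\flat\|\lesssim W^{-m}(\Lambda W)^{1/2}\qquad(0<W<k^{-2}).
\end{equation}

Now we use a contour integral of Pleijel type \cite{Pl}. Let $\Gamma$ be the broken line with vertices $-\Lambda$, $-\Lambda-i\Lambda$, $E-i\Lambda$, $E$. For $t\ge0$, $t\ne E$, the residue theorem gives
$$-\frac1\pi\Im\int_\Gamma\frac{(E-\lambda)^{m-1}}{(t-\lambda)^m}\,d\lambda=1_{t<E}.$$
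We apply this with $t=\lambda_j$ and with $t=Q\xi\cdot\xi$. For almost every $E$ we find
$$
\begin{aligned}
D(Q,E)&:=N(Q,E)-\frac1{\sqrt{\det Q}}\sum_{|\gamma|\le L}a(\gamma)j(E,|\gamma|_Q)\\
&\phantom{:}=-\frac1\pi\Im\int_\Gamma(E-\lambda)^{m-1}(Z_m-Z_m^\flat)\,d\lambda .
\end{aligned}
$$
On the first two sides of $\Gamma$ the difference $Z_m^0-Z_m^\flat$ is negligible, and these sides contribute $O(\rho^2)$ by Lemma~\ref{images} with $W=\Lambda$. On the third side we use (\ref{flat}), (\ref{tiny}) and Minkowski's inequality. Thus the mean square of $D$ over $\mathcal C\times[\Lambda,2\Lambda]$ is $O(k^{2/3+C\eps})$.

Since $D(tQ,tE)=D(Q,E)$ and $\mathcal C$ is arbitrary, the average over $E$ can be removed:
\begin{equation}\label{D}
\int_{\mathcal C}|D(Q,E)|^2dQ\lesssim k^{2/3+C\eps}\qquad\text{for every }E\in[\Lambda,2\Lambda].
\end{equation}
Finally, for $x\ge1$ we have
\begin{equation}\label{J}
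J_1(x)=\Re\bigl(x^{-1/2}e^{ix}S(x)\bigr),\qquad S(x)=\sqrt{2/\pi}\,e^{-3\pi i/4}+O(1/x),
\end{equation}
and $S^{(n)}(x)=O(x^{-n-1})$ for $n\ge1$. By Lemma~\ref{orth}, the terms with $L<|\gamma|\le k^{1/3}$ have mean square $O(k^{2/3+C\eps})$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Weyl remainder and number variance}

Throughout this section $\psi\in C_0^\infty(\mathcal P)$ is a probability density. We shall use the following consequence of Lemma~\ref{orth} and (\ref{J}): for $R\ge1$ and $\Lambda\le E\le2\Lambda$,
\begin{equation}\label{tail}
\int\Bigl|\sum_{R<|\gamma|\le L}a(\gamma)j(E,|\gamma|_Q)\Bigr|^2\psi\,dQ\lesssim k/R .
\end{equation}

\begin{thm}\label{weyl}
Let $X$ be any translation surface, and let $\Delta N(Q,\Lambda)=N(Q,\Lambda)-A\Lambda/(4\pi\sqrt{\det Q})$. Then
$$\lim_{\Lambda\to\infty}\Lambda^{-1/2}\int|\Delta N(Q,\Lambda)|^2\psi\,dQ=\frac1{2\pi^3}\int\sum_{\gamma\ne0}\frac{a(\gamma)^2}{|\gamma|_Q^3}\,\frac{\psi\,dQ}{\det Q},$$
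and the limit is finite and positive. For almost every $Q$ and every $\delta>0$,
$$\frac1\Lambda\int_\Lambda^{2\Lambda}|\Delta N(Q,E)|^2dE=O(\Lambda^{1/2+\delta}).$$
\end{thm}
\begin{proof}
By (\ref{D}) and (\ref{tail}), up to an error of mean square $O(k/R)+o(k)$, the function $\Delta N$ equals the finite sum
$$\frac{k^{1/2}}{\sqrt{2\pi^3\det Q}}\sum_{0<|\gamma|\le R}a(\gamma)\,|\gamma|_Q^{-3/2}\cos(k|\gamma|_Q-3\pi/4).$$
As $k\to\infty$, only the pairs $\gamma'=\pm\gamma$ survive in its mean square. Now let $R\to\infty$. The series converges by (\ref{masur}), and it is positive because $X$ contains a cylinder. The last assertion follows from Chebyshev's inequality and the Borel--Cantelli lemma along $\Lambda=2^n$.
\end{proof}

Let $\nu$ be an ergodic $SL_2(\R)$-invariant probability measure on a stratum of surfaces of unit area. Examples are the Masur--Veech measure on a connected component and the measure on a closed orbit.

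We use the theorems of Veech \cite{Ve} and Eskin--Masur \cite{EM}. They state that, for a measurable $SL_2(\R)$-equivariant collection of cylinders, the number of its members with circumference at most $R$ has $\nu$-mean ${\rm const}\cdot\pi R^2$, and is asymptotic to this mean for $\nu$-almost every $X$. Passing to level sets, we may attach bounded invariant weights to the cylinders.

For each $n\ge1$ give an oriented cylinder $C$ with holonomy $v_C$ the weight $\Area(C)\,a(nv_C)$. Sum over $n$, using Masur's bound for large $n$. We obtain a constant $0<c(\nu)<\infty$ such that
\begin{equation}\label{SV}
\sum_{0<|\gamma|\le R}a(\gamma)^2\sim c(\nu)\,\pi R^2\qquad\text{for $\nu$-almost every }X.
\end{equation}
In the same way, $\sum_{0<|\gamma|\le R}a(\gamma)$ is $\nu$-integrable.

\begin{thm}\label{comp}
Choose $X$ at random with a bounded, compactly supported density with respect to $\nu$. Choose $Q$ independently, with density $\psi$. Let $\delta>0$, and let $\Lambda\to\infty$ with $\Lambda^{1/3+\delta}\le W=o(\Lambda^{1/2})$. Then
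$$\mathbb E\Bigl|N(Q,\Lambda+W)-N(Q,\Lambda)-\frac{W}{4\pi\sqrt{\det Q}}\Bigr|^2\sim\chi\;\mathbb E\,\frac W{4\pi\sqrt{\det Q}},\qquad \chi=2c(\nu)>0 .$$
\end{thm}
\begin{proof}
Here $\ell=k/W\to\infty$. Take $\eps$ so small that $k^{2/3+C\eps}=o(W)$ and $\ell=o(L)$. By (\ref{D}) and (\ref{J}), up to an error of mean square $o(W)$, the quantity under the modulus equals
$$\sum_{0<|\gamma|\le L}a(\gamma)\,\frac{j(\Lambda+W,r)-j(\Lambda,r)}{\sqrt{\det Q}}=\sum_{0<|\gamma|\le L}a(\gamma)\,\Re\bigl(e^{ikr}b_\gamma\bigr),\qquad r=|\gamma|_Q .$$

Fix a large $M$. By (\ref{tail}), the terms with $|\gamma|>M\ell$ have mean square $O(W/M)$. For $|\gamma|\le M\ell$, all derivatives of $b_\gamma$ are $O(k^{1/2}|\gamma|^{-1/2}/\ell)$, with constants independent of $M$ when $|\gamma|\le\ell$. By Lemma~\ref{orth}, the terms with $|\gamma|<\ell/M$ also have mean square $O(W/M)$. In the remaining range $\ell/M\le|\gamma|\le M\ell$,
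$$|b_\gamma|^2=\frac{2k}{\pi^3r^3\det Q}\Bigl(\sin^2\frac r{4\ell}+o(1)\Bigr).$$

Expand the square of the remaining sum and integrate in $Q$. Terms with phase $k(r+r')$ are negligible, and so are the pairs that are not close. The pairs $\gamma'=\pm\gamma$ give $\sum a(\gamma)^2|b_\gamma|^2$. By invariance of $\nu$ and Fubini's theorem, (\ref{SV}) holds for the ellipses $|\gamma|_Q\le R$ for almost every $(X,Q)$, with the extra factor $\sqrt{\det Q}$. Using (\ref{masur}) for dominated convergence, we see that these pairs contribute, up to $O(W/M)+o(W)$,
$$\mathbb E\,\frac{2k}{\pi^3\det Q}\,c(\nu)\sqrt{\det Q}\int_0^\infty\frac{\sin^2(r/4\ell)}{r^3}\,2\pi r\,dr=2c(\nu)\,\mathbb E\,\frac{W}{4\pi\sqrt{\det Q}} .$$

It remains to treat the close pairs with $\gamma'\ne\pm\gamma$. By (\ref{mass}), their contribution is $O_M(k\ell^{-3}\mathcal S)$. Here $\mathcal S$ is the sum of $a(\gamma)$ over those $0<|\gamma|\le M\ell$ which have such a partner. For a surface $Y$ let $f_\eta(Y)$ be the sum of $a(\gamma)$ over those $0<|\gamma|\le2M$ for which some $\gamma'\neq\gamma$ satisfies $a(\gamma')>0$ and $|\gamma-\gamma'|\le\eta$. The set $\{a>0\}$ is discrete, so $f_\eta\to0$ pointwise as $\eta\to0$. Hence $\int f_\eta\,d\nu\to0$ by dominated convergence.

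Let $g_\theta$ be the rotation by $\theta$ followed by ${\rm diag}(1/\ell,\ell)$. Each $\gamma$ counted in $\mathcal S$ satisfies $|g_\theta\gamma|\le2M$ for a set of $\theta$ of measure $\gtrsim\ell^{-2}$. Therefore
$$\mathcal S\lesssim\ell^2\int_0^{2\pi}f_\eta(g_\theta X)\,d\theta,\qquad\eta=\ell k^{\eps-1}\to0 .$$
Since $\nu$ is invariant and the density of $X$ is bounded, $\mathbb E\,\mathcal S=o(\ell^2)$. So these pairs contribute $o(k/\ell)=o(W)$. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{Remark}\rm
For the Masur--Veech measures in genus two the constant can be read off from known results. On almost every surface no two cylinders are parallel. The areas of the cylinders have distribution function $1-(1-x)^{D-2}$, where $D$ is the complex dimension of the stratum \cite{Vo}. Hence $\chi=\frac4D\cdot\frac{\pi^2}3c_{\rm area}$, with $c_{\rm area}$ normalized as in \cite{EKZ}. The values $\frac{\pi^2}3c_{\rm area}=\frac{10}9$ and $\frac54$ give $\chi=10/9$ for $\mathcal H(2)$ and $\chi=1$ for $\mathcal H(1,1)$. These numbers refer to the full spectrum, which contains both symmetry classes of the hyperelliptic involution.
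\end{Remark}

\appendix
\section{Appendix.}
\subsection{Proof of Lemmas~\ref{mean} and~\ref{reg}}

\begin{proof}[Proof of Lemma~\ref{mean}]
Choose a $1$-Lipschitz function $0\le\phi\le1$ supported in $U^+$ and equal to $1$ on the $\rho/2$-neighborhood of $U$. By consequence (a) of Lemma~\ref{CT}, $\|G1_U\|_{\HS}\le\|\phi G\phi\|_{\HS}$ up to a negligible term. Since $|\nabla\phi|\le1/(\ell d)\lesssim kd$, multiplication by $\phi$ is bounded in the norms $\|B^{\pm1/2}\cdot\|$.

Let $\Pi_j$ be the spectral projection of $B$ on $[2^j,2^{j+1})$, $j\ge0$. The operator $B-1$ is the Laplacian of the surface obtained by stretching $X$ by the factors $k$ and $kd\ge1$. The saddle connections of that surface have lengths bounded below. So its small discs are flat or conical, and its heat kernel is uniformly $O(1/t)$ for $t\le1$. Hence
\begin{equation}\label{lw}
\|1_V\Pi_j\|_{\HS}^2\lesssim2^j\Lambda d\Area(V)\qquad(V\subset X).
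\end{equation}
The kernel of $\phi G\phi$ is symmetric and the $\Pi_j$ are real. Therefore
$$\|\phi G\phi\|^2_{\HS}\le2\sum_{i\ge j}\|\Pi_i\phi G\phi\Pi_j\|^2_{\HS}\lesssim\sum_j2^{-j}\|B^{1/2}G\phi\Pi_j\|_{\HS}^2 .$$
By Lemma~\ref{CT} and (\ref{lw}), $\|B^{1/2}G\phi\Pi_j\|_{\HS}^2\lesssim W^{-2}\Lambda d$. So the terms with $j>\rho$ have a negligible sum.

For $f\in L^2$ the function $\Im\langle f,Gf\rangle$ is nonnegative, harmonic in $\Im\lambda<0$, and at most $\|f\|^2/W$. Its integral over $E\in\R$ is therefore at most $\pi\|f\|^2$. Apply (\ref{coer}) to $u=Gf$, and absorb the real part by the Cauchy--Schwarz inequality. This gives
$$W\|B^{1/2}Gf\|^2\lesssim\Im\langle f,Gf\rangle+\frac{\|f\|^2}{T^2W},\qquad\text{so}\qquad \int_\Lambda^{4\Lambda}\|B^{1/2}Gf\|^2dE\lesssim\frac{\|f\|^2}W .$$
Together with (\ref{lw}) for $V=U^+$, this bounds the integral over $E$ of each term with $j\le\rho$ by a constant times $W^{-1}\Lambda d\Area(U^+)$. The lemma follows.
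\end{proof}

\begin{proof}[Proof of Lemma~\ref{reg}]
By the hypothesis, the disc of radius $30\rho$ about a conical point is an embedded conical disc. The disc of radius $10\rho$ about a point at distance more than $10\rho$ from $\Sigma$ is an embedded flat disc. Thus every unit ball lies in a disc $D_0$ of radius at most $11\rho$ which sits inside a concentric flat or conical disc $D$, at distance at least $9\rho$ from $\partial D$.

For $2^{-1/2}\le s\le1$ let $\delta_s:D\to D$ be the dilation by $s$ about the center. Let $\phi$ be a smooth cutoff supported in $D$ and equal to $1$ on $D_0^+$. For $f$ supported in $D_0$ put
$$f_s=s^{-1}f\circ\delta_s^{-1},\qquad u=s^{-1}\phi\cdot\bigl(G(s^{-2}\lambda)f_s\bigr)\circ\delta_s .$$
Then $\|f_s\|=\|f\|$, and $f_s$ is supported in $D_0$. Moreover $(H_Q-\lambda)u=f+\mathcal Tf$, where $\mathcal T$ comes from the commutator $[H_Q,\phi]$ and has negligible norm by Lemma~\ref{CT}. Since $\|G\|_{\HS}$ is polynomial, we get, up to a negligible term,
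$$\|G(\lambda)1_{D_0}\|_{\HS}\le2\|G(s^{-2}\lambda)1_{D_0}\|_{\HS}\le4\|G(s^{-2}E-iW)1_{D_0}\|_{\HS}.$$
The last step uses the resolvent identity. As $s$ varies, $s^{-2}E$ sweeps out $[E,2E]$. Averaging over $s$ and applying Lemma~\ref{mean}, we find $\mu(D_0)\lesssim\rho^3Wd\cdot\ell^2d$.

Take a maximal $1$-separated subset of $U$. The balls of radius $1/2$ about its points are disjoint, lie in $U^+$, and have area $\gtrsim\ell^2d$. So $U$ is covered by $O(\Area(U^+)/\ell^2d)$ unit balls, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{images}}
\begin{proof}[Proof of Lemma~\ref{images}]
Every point of $U^+$ is joined to a nearest conical point by a segment of length at most $4\rho$. Hence $\Area(U^+)\lesssim\rho^2\ell^2d$.

Let $y\notin U$, and let $\pi$ be the exponential map at $y$, defined on $\{|x|_*<3\rho\}$. Its multiplicity is polynomial, since closed geodesics of $X$ have lengths bounded below. Also $\pi(\gamma)=y$ exactly when $y\in X_\gamma$. Let $\phi$ be a smooth cutoff supported in the domain of $\pi$ and equal to $1$ for $|x|_*\le\rho$. Denote by $u_j$ the push-forward of $\phi\Phi_j$ under $\pi$, that is, the sum over preimages, and let $u_0=\delta_y$. Then $(H_Q-\lambda)u_j=u_{j-1}+r_j$.

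By the contour shift in (b) and interior elliptic estimates, $\Phi_j$ and $\nabla\Phi_j$ are negligible for $|x|_*\ge\rho$. So the $r_j$ are negligible in $L^2$. We have
$$G^m(\cdot,y)=u_m-\sum_{j=1}^mG^{m-j+1}r_j ,$$
and $G(\cdot,y)=u_1-Gr_1$ has polynomial $L^2$ norm. Hence $G^m(y,y)$ differs from $\sum_{\gamma:\,y\in X_\gamma}\phi(\gamma)\Phi_m(\gamma)$ by a negligible amount. Integrating over $X\setminus U$, we obtain, up to a negligible term,
\begin{equation}\label{diff}
Z_m-Z_m^0=\Tr1_UG^m-\sum_{|\gamma|_*\le\rho}\Area(U\cap X_\gamma)\,\Phi_m(\gamma).
\end{equation}
The first term is at most $W^{-m}\mu(U)$. In view of (\ref{sup}) and the identity $W\ell^2=T$, the first estimate of the lemma will follow from
\begin{equation}\label{cyl}
\sum_{|\gamma|_*\le\rho}\Area(U\cap X_\gamma)\lesssim\rho^C\ell^2d .
\end{equation}

The term $\gamma=0$ satisfies this bound. Consider a maximal cylinder with circumference $b\le\rho$ and width $w$ in the metric $|\cdot|_*$. It carries $O(\rho/b)$ of the vectors $\gamma$, and it meets $U$ in area $O(b\min(w,\rho)\ell^2d)$. So it contributes $O(\rho\min(w,\rho)\ell^2d)$ to (\ref{cyl}).

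Group the cylinders according to the dyadic sizes of $b$ and $w$. If two cylinders of one group meet, a closed geodesic of one crosses the other, so the angle between them is $\gtrsim w/b$. The number of pairwise disjoint maximal cylinders is bounded in terms of the stratum. Hence a group has $O(1+b/w)$ members and contributes $O(\rho^2\ell^2d)$. The cylinders with $w<e^{-\rho}$ contribute a negligible amount, since their number is polynomial. The others form $O(\rho^2)$ groups. This proves (\ref{cyl}).

Finally, let $\kappa=\infty$ and $W\ge k^{3/2}$. Formula (\ref{diff}) still holds for the stated range of $\lambda$, and only $\gamma=0$ occurs in it. We have $|\Phi_m(0)|\lesssim W^{1-m}$. The spectral theorem and (\ref{lw}) give $\mu(U)\lesssim\Lambda\Area(U)\lesssim\rho^2T^2$. This proves the last assertion.
\end{proof}

\end{document}
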